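\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\newcommand{\segment}[2]{\subsection{#2}\label{#1}}
\newcommand{\ssegment}[2]{\subsubsection{#2}\label{#1}}
\theoremstyle{definition}
\newtheorem{sprop}[subsection]{Proposition}
\newtheorem{slm}[subsection]{Lemma}
\newtheorem{ssthm}[subsubsection]{Theorem}
\newtheorem{sscor}[subsubsection]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\aA}{\mathfrak{a}}
\newcommand{\bB}{\mathfrak{b}}
\newcommand{\cC}{\mathfrak{c}}
\newcommand{\eE}{\mathfrak{e}}
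\newcommand{\mM}{\mathfrak{m}}
\newcommand{\nN}{\mathfrak{n}}
\newcommand{\pP}{\mathfrak{p}}
\newcommand{\qQ}{\mathfrak{q}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Li}{\operatorname{Li}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Liu}{\Li^{\mathfrak{u}}}
\newcommand{\logu}{\log^{\mathfrak{u}}}
\newcommand{\un}{\mathrm{un}}

\title[The integral depth-1 conjecture]{The integral depth-1 conjecture, Zagier's conjecture, and halting in computational Chabauty--Kim theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the integral depth-1 conjecture of Dan-Cohen--Corwin, over every number field and in every weight. Goncharov's depth conjecture for mixed Tate motives over number fields follows, as does Zagier's conjecture on special values of Dedekind zeta functions. The proof is analytic: it compares the statistics of large families of solutions to the $S$-unit equation. As an application, we compute the polylogarithmic Chabauty--Kim loci of the thrice punctured line by an algorithm which always halts. Of the three conjectures assumed in the point-counting theorem of Dan-Cohen--Corwin, only convergence of the loci remains, and it is equivalent to the halting of our point-counting algorithm.
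\end{abstract}

\maketitle

\section{Introduction}

Continuing the work of \cite{DW1, DW2, DC, CDC}, Dan-Cohen--Corwin \cite{DCC} turned Kim's method for $X = \mathbb{P}^1 \setminus \{0,1,\infty\}$ over an open subscheme $Z \subset \Spec \ZZ$ into an explicit algorithm. Their point-counting theorem says that the output is $X(Z)$, and that there is an output if three conjectures hold. These are the nonvanishing of $p$-adic zeta values, their \emph{integral depth-1 conjecture}, and a polylogarithmic form of Kim's conjecture. The recent algorithm of Corwin--Dan-Cohen--L\"udtke \cite{CDL} uses the full fundamental group. Its halting rests on Kim's conjecture, an integral form of Goncharov's conjecture, the $p$-adic period conjecture, and a conjecture on multiple zeta values.

Here we prove the integral depth-1 conjecture, and we remove the need for $p$-adic zeta values. We do not prove the polylogarithmic form of Kim's conjecture.\footnote{Its analogue over larger number fields can fail; see Li--L\"udtke \cite[\S6.4]{LL} and the discussion in \cite{CDL}.} It becomes the only hypothesis, and it is necessary as well as sufficient for our algorithm to halt.

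The integral depth-1 conjecture asks that classical polylogarithms of $S$-integral points generate the coordinate ring of the Goncharov quotient, for suitable initial segments $S$ of the primes. It was modeled on the half-weight 2 case treated in \cite{DW1}. Our proof works for all sufficiently long initial segments and over any number field $F$. In that generality the statement contains Zagier's conjecture \cite{Zag} on $\zeta_F(n)$. For general $F$ this was known for $n=2$ by work of Bloch, Suslin and Zagier, for $n=3$ by Goncharov \cite{Gon1}, and for $n=4$ by Goncharov--Rudenko \cite{GR}. The closest result in arbitrary weight is due to Kupers--Rudenko--Sierra \cite{KRS}. They show that \emph{multiple} polylogarithms span the motivic Lie coalgebra of $F$, and deduce a formula for $\zeta_F(n)$ in terms of these. They point out that the passage to classical polylogarithms would follow from the depth conjecture. We prove the motivic depth conjecture for $F$ in all depths, without using their theorem.

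The idea is as follows. Over $\RR$, the Lie algebra of the mixed Tate Galois group is generated by its degree $-1$ part and by the real period functionals. So a linear form which kills all polylogarithms gives an identity, valid at every $S$-integral point $x$, between the valuations of $x$ and $1-x$ and the single-valued polylogarithms of the conjugates of $x$. We single out a largest coefficient of this identity. It involves boundedly many primes. We then construct families of solutions to the $S$-unit equation in which the exponents of these primes are prescribed, while the low moments of all other exponents are asymptotically independent of the prescription. Averaging over the families shows that the chosen coefficient is small, a contradiction. Since we have normalized by a largest coefficient, errors of size $o(1)$ are enough to give an exact result.

Several ingredients have a history. Zagier observed that the abundance of solutions to $S$-unit equations produces elements of his higher Bloch groups in every weight; the difficulty is to control their regulators. Smooth solutions to $a+b=c$ were counted by Lagarias--Soundararajan \cite{LS}, Drappeau \cite{Dra} and Harper \cite{Har}. Our use of a small random multiplier follows the Daboussi--K\'atai argument \cite{Kat}, applied to homogeneous equations by Frantzikinakis--Host \cite{FH}. We absorb small primes by a form of the $W$-trick \cite{Gre}. One cannot rule out that smooth numbers lie in a subgroup of bounded index to a large modulus, as in Soundararajan \cite{Snd}; section \ref{corr} deals with this. The passage from depth one to higher depth uses a formula of Charlton--Gangl--Radchenko--Rudenko \cite{CGRR}, who made that passage for quadratically closed fields.

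\section{Conjectures and theorems}

We collect the results we quote and state those we prove. Theorem \ref{indep} occupies sections \ref{setup}--\ref{indepsec}, which involve no motives. Its motivic consequences are drawn in section \ref{basis}, and the algorithms are constructed in sections \ref{loci} and \ref{count}.

\segment{mtm}{Mixed Tate motives}
Let $F$ be a number field of degree $d$ with ring of integers $\Oo$. Let $Z$ be $\Spec F$ or an open subscheme of $\Spec \Oo$. By Deligne--Goncharov \cite{DG}, mixed Tate motives over $Z$, with the canonical graded fiber functor $\omega$, have Galois group $\pi_1^\un(Z) \rtimes \Gm$. Let $A(Z)$ be the coordinate ring of $\pi_1^\un(Z)$, let $L(Z) = A_{>0}/A_{>0}^2$ be its Lie coalgebra, and let $\nN(Z)$ be its graded Lie algebra, so $\nN_{-k} = L_k^\vee$. The kernel of the cobracket on $L_k$ is
\[
E_1 = \Oo(Z)^\times \otimes \QQ, \qquad E_k = K_{2k-1}(F)\otimes \QQ \quad (k \ge 2).
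\]
For $Z$ open, the Lie algebra $\nN(Z)$ is free on any homogeneous elements which restrict to bases of the spaces $E_k^\vee$. This remains true after extension of scalars.

Let $S_y$ be the set of primes of $\Oo$ of norm $\le y$, and put $Z_{>y} = \Spec \Oo \setminus S_y$. Then $L(F)$ is the increasing union of the $L(Z_{>y})$.

\segment{gq}{Polylogarithms and the Goncharov quotient}
The Goncharov quotient is $\nN^G = \nN/[\nN_{\le -2}, \nN_{\le -2}]$. It corresponds to subspaces $L^G \subset L$ and $A^G \subset A$. A point $x \in X(Z)$ has motivic polylogarithms $\Liu_k(x) \in A_k^G(Z)$, and we use the same symbols for their classes in $L^G_k(Z)$. The coproduct formula \cite{Gon3}
\[
\Delta' \Liu_k(x) = \sum_{i=1}^{k-1} \frac{\logu(x)^i}{i!} \otimes \Liu_{k-i}(x)
\]
gives, for $\tau, \tau' \in \nN_{-1} = E_1^\vee$ and $\nu \in \nN_{-k}$ with $k \ge 2$,
\begin{equation}\label{bracket}
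\begin{aligned}
\langle \Liu_2(x), [\tau,\tau'] \rangle &= \tau'(x)\tau(1-x) - \tau(x)\tau'(1-x),\\
\langle \Liu_{k+1}(x), [\tau,\nu] \rangle &= \tau(x)\, \langle \Liu_k(x), \nu \rangle .
\end{aligned}
\end{equation}

\segment{real}{Real periods}
Let $\Sigma$ contain one embedding $F \to \CC$ for each archimedean place. Let $\Sigma_k$ be $\Sigma$ for $k$ odd, and the set of nonreal members of $\Sigma$ for $k$ even. Write $\Re_k$ for the real part if $k$ is odd and the imaginary part if $k$ is even. Zagier's single-valued polylogarithm is
\[
\Ll_k(z) = \Re_k \sum_{j=0}^{k-1} \frac{2^j B_j}{j!} (\log|z|)^j \Li_{k-j}(z).
\]
In particular $\Ll_1(z) = -\log|1-z|$. For $k \ge 2$, the Hodge realization at $\si$ provides a linear form $r_{k,\si}: L_k(F) \to \RR$ with
\[
r_{k,\si}(\Liu_k(x)) = \Ll_k(\si x),
\]
whose restriction to $E_k$ is the regulator up to a nonzero rational factor \cite{BD, DG}. By Borel's theorem \cite{Bor, Bur}, the $r_{k,\si}$ with $\si \in \Sigma_k$ restrict to a basis of $E_k^\vee \otimes \RR$. Moreover, for any basis $(e_j)$ of $E_k$,
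\begin{equation}\label{borel}
\zeta_F(k) \in \QQ^\times \cdot \pi^{k(d - \#\Sigma_k)}\, |D_F|^{-1/2} \det \big(r_{k,\si}(e_j)\big),
\end{equation}
where $D_F$ is the discriminant.

\segment{depthseg}{The depth conjectures}
Our main theorem is the following.

\begin{ssthm}[Spanning]\label{span}
Let $F$ be a number field and $n \ge 2$. For all sufficiently large $y$, the vectors
\[
\big(\Liu_2(x), \dots, \Liu_n(x)\big), \qquad x \in X(Z_{>y}),
\]
span $L_2^G(Z_{>y}) \oplus \dots \oplus L_n^G(Z_{>y})$ over $\QQ$.
\end{ssthm}

Homogeneous elements which span the indecomposables of a connected graded algebra generate it. So we obtain the next statement, whose case $F = \QQ$ implies the integral depth-1 conjecture of \cite{DCC}.

\begin{sscor}[Integral depth one]\label{intdepth}
For all sufficiently large $y$, the subalgebra of $A^G(Z_{>y})$ generated in degrees $\le n$ is generated by logarithms of $S_y$-units and by the $\Liu_k(x)$ with $2 \le k \le n$ and $x \in X(Z_{>y})$.
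\end{sscor}

Since $E_n \subset L_n^G$, theorem \ref{span} and formula \eqref{borel} also give the following.

\begin{sscor}[Zagier's conjecture]\label{zagier}
For every number field $F$ and every $n \ge 2$, the subspace $K_{2n-1}(F)\otimes\QQ$ of $L_n(F)$ has a basis consisting of finite sums $\sum_x c_{j,x} \Liu_n(x)$ with $c_{j,x} \in \QQ$ and $x \in F \setminus \{0,1\}$. Consequently
\[
\zeta_F(n) \in \QQ^\times \cdot \pi^{n(d - \#\Sigma_n)}\, |D_F|^{-1/2}
\det \Big( \sum_x c_{j,x}\, \Ll_n(\si x) \Big)_{j,\ \si \in \Sigma_n}.
\]
\end{sscor}

For $n \ge 2$, let $D_kL_n \subset L_n(F)$ be the span of the motivic multiple polylogarithms of depth $\le k$ with arguments in $F$. Let $C_kL_n \subset L_n(F)$ be the annihilator of all brackets of $k+1$ elements of $\nN_{\le -2}$. The motivic form of Goncharov's depth conjecture \cite{Gon2, Gon3} is the following statement.

\begin{ssthm}[Depth]\label{depth}
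For every number field, and all $n \ge 2$ and $k \ge 1$, we have $D_kL_n = C_kL_n$.
\end{ssthm}

\ssegment{rmkrel}{Remark}
For $k \ge \lfloor n/2 \rfloor$ we have $C_kL_n = L_n$, so this recovers \cite[Corollary B]{KRS}. All our statements concern motivic classes. We do not claim that every relation among the $\Liu_n(x)$ comes from a functional equation of $\Li_n$.

\segment{appl}{Application to integral points}
Let $Z$ be open in $\Spec \ZZ$ and let $p \in Z$. Evaluation of $\Gm$-equivariant cocycles with values in the depth $n$ polylogarithmic quotient has a scheme theoretic image, defined by an ideal of $A^G(Z)[\logu, \Liu_1, \dots, \Liu_n]$. Apply the $p$-adic period map to the coefficients, substitute Coleman's functions for the variables, and close up under $z \mapsto 1-z$ and $z \mapsto 1/z$. The resulting functions define the locally analytic space $X(\Zp)_n$ of \cite{DCC}, which contains $X(Z)$. We say that the loci \emph{converge at $p$} if $X(\Zp)_n$ is the reduced space $X(Z)$ for some $n$. It is conjectured in \cite{DCC} that this holds for every $p \in Z$.

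\begin{ssthm}[Point-counting]\label{pc}
\leavevmode
\begin{enumerate}
\item There is an algorithm which halts for every $Z$, every $p \in Z$ and every $n$, and computes equations for $X(\Zp)_n$ to any prescribed precision.
\item The point-counting algorithm of section \ref{count} halts on the input $Z$ if and only if the loci converge at some $p \in Z$. When it halts, its output is $X(Z)$.
\end{enumerate}
\end{ssthm}

\segment{indepseg}{Independence of valuations}
Return to a general number field. Put $F_\infty = F \otimes \RR$. Let $U$ be the open set of $t \in F_\infty$ with $t_\si \ne 0,1$ for all $\si$ and $t_\si < 0$ for real $\si$. For an $S_y$-unit $x$ put
\[
\vv(x) = \big(\la_\pP v_\pP(x)\big)_{\pP \in S_y}, \qquad \la_\pP = \frac{\log \Nm \pP}{\log y}.
\]
A real polynomial $\Phi(u,w)$ on $\RR^{S_y} \times \RR^{S_y}$ is \emph{of type $n$} if it has total degree $\le n$ and degree $\le 1$ in $w$.

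\begin{ssthm}[Independence]\label{indep}
Fix $n \ge 1$, a prime $\pP_0$, and a finite linearly independent set $\mathcal F$ of continuous functions $U \to \RR$. The following holds for all sufficiently large $y$. Let $\Phi_f$ $(f \in \mathcal F)$ be polynomials of type $n$ which involve neither $u_{\pP_0}$ nor $w_{\pP_0}$. If
\[
\sum_{f \in \mathcal F} f(x)\, \Phi_f\big(\vv(x), \vv(1-x)\big) = 0
\qquad \text{for all } x \in X(Z_{>y}) \cap U,
\]
then every $\Phi_f$ is zero.
\end{ssthm}

\noindent One prime has to be left out because of the product formula.

\section{Setup}\label{setup}

\segment{conv}{Conventions}
In sections \ref{setup}--\ref{indepsec}, $y$ tends to infinity along a sequence. Everything may depend on $y$ unless it is called \emph{fixed}. Implied constants depend only on fixed data, which include $F$ and $n$. Random objects take finitely many values for each $y$, and bounds on them are meant uniformly over these values.

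Fix $m$, and let $T \subset S_y$ have at most $m$ elements. Put
\[
y_1 = \log\log y, \quad y_0 = \log\log y_1, \quad M_0 = \exp\sqrt{\log y}, \quad P = T \cup S_{y_0}.
\]
We give $F_\infty$ the norm $|z| = \max_\si |z_\si|$, and $\RR^{S_y}$ the $\ell^1$-norm. A nonzero element of $\Oo$ is \emph{smooth} if it is an $S_y$-unit. In that case $\|\vv(z)\| = \log \Nm(z)/\log y$. A \emph{test polynomial} is a polynomial of type $n$ with coefficients $O(1)$. Test polynomials are bounded and Lipschitz on $\ell^1$-bounded sets, uniformly in $y$.

\segment{lattice}{Lattice points and primes}
A nonzero element of a fractional ideal $\aA$ has $|z| \ge \Nm \aA^{1/d}$. By Minkowski's second theorem, $\aA$ therefore has a fundamental domain of diameter $\ll \Nm\aA^{1/d}$. So a ball of radius $R$ contains $\ll 1 + R^d/\Nm \aA$ points of any coset of $\aA$, and it contains $(c_F + o(1))R^d/\Nm\aA$ of them if $\Nm \aA = o(R^d)$. We use this freely. We also use Mertens' estimate
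\[
\sum_{\pP \in S_x} \frac{\log \Nm\pP}{\Nm \pP} = \log x + O(1),
\]
and the bound $\prod_{\pP \in S_{y_1}} \Nm\pP \le (\log y)^{O(1)}$.

\segment{diffuse}{Diffuse ideals}
A random nonzero ideal $\bB \subset \Oo$, or a random generator of it, is \emph{diffuse} if
\[
\sum_\pP \Prob(\pP \mid \bB)^2 = o(1).
\]
A product of boundedly many diffuse ideals is diffuse. By Cauchy--Schwarz, two independent diffuse ideals are coprime with probability $1 - o(1)$.

Let $\mathcal B$ be a ball of radius $R \ge M_0^{1/2}$ contained in $\{0 < |z| \le R^2\}$. An element \emph{sampled from $\mathcal B$} is a uniformly random element $z$ of $\Oo \cap \mathcal B$ prime to $T \cup S_{y_1}$. For $\pP \notin S_{y_1}$, lattice point counting shows that each class modulo $\pP$ has probability
\begin{equation}\label{class}
\ll \Nm\pP^{-1} + R^{-1/3}.
\end{equation}
(Prove this first without the condition at $T$; it then shows that this condition removes a proportion $o(1)$.) Since $z$ has $O(\log R)$ prime factors, we get
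\begin{equation}\label{sample}
\sum_\pP \Prob(\pP \mid z)^2 \ll \sum_{\pP \notin S_{y_1}} \Nm\pP^{-2} + R^{-1/3}\log R \ll 1/y_1 .
\end{equation}
In particular $z$ is diffuse.

\begin{slm}\label{smooth}
Fix an integer $K \ge 3$. There are constants $c(K) > 0$ and $s(K,m)$ with the following property for large $y$. Let
\[
y^3 \le M \le y^K, \qquad 1/\log y \le \eta \le 1/2, \qquad s(K,m) \le s \le y_1.
\]
Among the $z \in \Oo$ prime to $S_s$ with $|z - M| \le \eta M$, a proportion at least $c(K)$ are smooth, squarefree and prime to $T$.
\end{slm}

\begin{proof}
Put $r = 2dK$. Consider the primes with norm between $(M^d y^{-1/2})^{1/r}$ and $(M^d y^{-1/4})^{1/r}$. Their norms lie in $[y^{1/r}, y^{1/2}]$, and the sum of the reciprocal norms is $\gg_K 1$. So $\sum 1/\Nm\mM \gg_K 1$, where $\mM$ runs over products of $r$ distinct such primes.

Each $\mM$ divides a proportion $(1+o(1))/\Nm\mM$ of our elements $z$, and each $z$ is divisible by $O_K(1)$ ideals $\mM$. Hence a proportion $\gg_K 1$ of the $z$ are divisible by some $\mM$. These are smooth, since the cofactor has norm $\ll y^{1/2}$.

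The proportion of $z$ divisible by a prime of $T$, or by the square of a prime of $S_y$, is $\ll (m+1)/s$. Take $s(K,m)$ large.
\end{proof}

\segment{hensel}{Local powers}
For a positive integer $h$, Hensel's lemma gives
\[
1 + h^2\pP\Oo_\pP \subset (\Oo_\pP^\times)^h.
\]
The index of $(\Oo_\pP^\times)^h$ in $\Oo_\pP^\times$ is at most $h^{d+1}$.

\section{Correctors}\label{corr}

We need smooth elements which are exactly equidistributed in a subgroup, to a modulus much larger than $y$. It is essential that the exponent $h$ below does not depend on the size of the modulus.

\begin{sprop}\label{corrector}
There is an even integer $h$, depending only on $F$ and $m$, such that $\pP^h\Oo_\pP \subset h^2\pP^2\Oo_\pP$ for all $\pP$ and the following holds. Let $\qQ$ be an ideal of norm $y^{O(1)}$ whose prime factors lie in $P$, and put $G = (\Oo/\qQ)^\times$. Then there is a fixed $K_1$ such that, for $y^{K_1} \le M \le y^{O(1)}$, there is a random smooth element $\ka$ which is diffuse, is prime to $P$, satisfies $|\ka/M - 1| = o(1)$, and is uniformly distributed on $G^h$ modulo $\qQ$.
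\end{sprop}

\noindent We call $\ka$ a \emph{corrector of size $M$}.

\begin{proof}
Let $z_K$ be sampled from the ball of center $y^K$ and radius $y^K/\log y$, and conditioned to be smooth. By lemma \ref{smooth} it satisfies \eqref{sample}. Let $\mathfrak r$ be an ideal supported in $P$ of norm $\le y^{K-1}$. By the same lemma, the law of $z_K$ on $(\Oo/\mathfrak r)^\times$ is at most $B_K = \lceil 2/c(K) \rceil$ times the uniform law. Parseval's identity gives
\begin{equation}\label{parseval}
\sum_{\chi \bmod \mathfrak r} |\EE\chi(z_K)|^2 \le B_K.
\end{equation}
If $\chi$ has order $> 4B_K$, then $|\EE\chi^j(z_K)|^2 < 1/4$ for some $j \le 4B_K$. With $z_K'$ an independent copy of $z_K$,
\[
1 - |\EE\chi^j(z_K)|^2 = \tfrac12 \EE|\chi^j(z_K) - \chi^j(z_K')|^2 \le j^2\big(1 - |\EE\chi(z_K)|^2\big).
\]
Thus
\begin{equation}\label{gap}
|\EE\chi(z_K)|^2 \le 1 - \frac{1}{32B_K^2} \qquad \text{if $\chi \bmod \mathfrak r$ has order} > 4B_K.
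\end{equation}

Put $K_0 = m+3$ and let $h$ be a large multiple of $(4B_{K_0})!$. The condition on $\pP^h$ then holds, since $v_\pP(h) \le d\log_2 h$. Fix $K \ge K_0$ with $\Nm\qQ \le y^{K-1}$, and let $z$ be the product of independent copies of $z_K$ and $z_{K_0}$.

Let $\chi$ be a character of $G$ with $\chi^h \ne 1$. Its order $j$ exceeds $4B_{K_0}$. If $j > 4B_K$, then \eqref{gap} applies to $z_K$. Otherwise, by \S\ref{hensel}, the conductor of $\chi$ divides $j^2\prod_{\pP \in P}\pP$. This has norm $\le y^{m+1}$, so \eqref{gap} applies to $z_{K_0}$. In both cases $|\EE\chi(z)| \le 1 - c$ for a fixed $c > 0$.

Fix $r \ge 2$ with $B_K(1-c)^{r-2} \le 1/2$. Let $z^{(r)}$ be a product of $r$ independent copies of $z$, and let $g$ be its density relative to the uniform law on $G$. By Fourier inversion and \eqref{parseval}, $g$ differs everywhere by at most $1/2$ from its average over cosets of $G^h$. So $g \ge 1/2$ on some coset. Choose a class uniformly in that coset, and let $\ka'$ be distributed as $z^{(r)}$ conditioned to lie in the class. The law of $\ka'$ is at most $2[G:G^h]$ times that of $z^{(r)}$. Since
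\[
[G:G^h] \le h^{(d+1)\#P} \le (\log y_1)^{O(1)},
\]
estimate \eqref{sample} shows that $\ka'$ is diffuse.

If $\ka''$ is an independent copy of $\ka'$, then $\ka'(\ka'')^{h-1}$ is a corrector of size $y^{hr(K+K_0)}$. Put $K_1 = hr(K+K_0)+3h$. To reach the size $M$, multiply by the $h$th power of an independent smooth element chosen like $z_K$, at the appropriate scale $\ge y^3$.
\end{proof}

\section{Counting solutions}\label{circle}

\segment{fourier}{Notation}
Put $e(z) = \exp(2\pi i \operatorname{Tr} z)$. Let $\aA^*$ be the trace dual of an ideal $\aA$, and put $\Gamma(\aA) = \aA^*/\Oo^*$. We normalize Haar measure on $F_\infty$ so that $\mathbb T = F_\infty/\Oo^*$ has volume $1$. For a function $\mu$ on $\Oo$ put $\hat\mu(\al) = \sum_\xi \mu(\xi)e(\al\xi)$.

Fix an even $C^\infty$ function $\Omega$ on $F_\infty$ with compact support and nonnegative Fourier transform, such that $0 \le \Omega \le 1 = \Omega(0)$. Put
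\[
D_R(z) = \int_{F_\infty} \Omega(\theta/R)\, e(\theta z)\, d\theta \ge 0.
\]
Up to a constant factor, this is an approximate identity as $R \to \infty$.

A function $\mu \ge 0$ is \emph{spread over $\aA$ at scale $N$} if it is supported on elements $\xi \in \aA$ with $|\xi| \ll N$, and $\mu \ll \Nm\aA/N^d$. Then $\mu \ll \rho$, where
\[
\rho(\xi) = \one[\xi \in \aA]\, \Nm\aA\, N^{-d} D_c(\xi/N)
\]
and $c>0$ is small and fixed. If $\Nm\aA = o(N^d)$, Poisson summation gives
\begin{equation}\label{poisson}
\hat\rho(0) \asymp 1, \qquad \hat\rho(\al) = 0 \ \text{ unless } \dist(\al, \aA^*) \ll 1/N.
\end{equation}

\begin{slm}[Large sieve]\label{sieve}
Let $N \ge y$, and let $\mu$ be spread over $\aA$ at scale $N$, with $\Nm\aA \le N^{1/10}$. Let $\ga$ run over the union of the groups $\Gamma(\eE)$ with $\eE$ prime to $\aA$ and $\Nm\eE \le N^{1/5}$. Then $\sum_\ga |\hat\mu(\al+\ga)|^2 \ll 1$, uniformly in $\al$.
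\end{slm}

\begin{proof}
Let $\ga \in \Gamma(\eE)$ and $\ga' \in \Gamma(\eE')$ be distinct. Their difference lies in $(\aA\eE\eE')^*$ but not in $\aA^*$, so its distance from $\aA^*$ is $\gg N^{-1/2}$. By \eqref{poisson}, the functions $e((\al+\ga)\xi)$ are orthogonal in $L^2(\rho)$. Apply Bessel's inequality to the bounded function $\mu/\rho$.
\end{proof}

\segment{situation}{The situation}
Fix a closed ball $\mathcal B_0 \subset F_\infty^\times$, and let $\be$ be sampled from $M_0\mathcal B_0$. The law of $\be/M_0$ tends to the uniform law on $\mathcal B_0$. Let $N \ge y$ and $N' = N/M_0^h$. Let $a, b \in \Oo$ be coprime and nonzero, with $ab$ divisible by every prime of $S_{y_0}$.

Let $(\bB_1, \mu_1)$, $(\bB_2, \mu_2)$, $(\bB_3, \mu')$ be random pairs, independent of each other and of $\be$. Assume that the ideals $\bB_j$ are diffuse and prime to $ab$, and that
\[
\aA_1 = a\bB_1, \qquad \aA_2 = b\bB_2, \qquad \aA_3 = \bB_3
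\]
have norms $\le N^{1/10}$. Assume that $\mu_1$ and $\mu_2$ are spread over $\aA_1$ and $\aA_2$ at scale $N$, and that $\mu'$ is spread over $\aA_3$ at scale $N'$. Let $\one_{\rm cop}$ indicate that $\aA_1$, $\aA_2$, $\be\aA_3$ are pairwise coprime. For a function $f$ on $\Oo$ put
\[
\Lambda(f) = \EE_\be \one_{\rm cop} \sum_{\xi_1,\xi_2,\xi} \mu_1(\xi_1)\mu_2(\xi_2)\mu'(\xi)\, f(\xi_1 + \xi_2 - \be^h\xi).
\]
We compare the equation with its local approximation, that is, the functions
\[
\de(z) = N^d\,\one[z = 0], \qquad \de_{k,R}(z) = \Nm(kab)\, \one[kab \mid z]\, D_R(z/N).
\]

\begin{sprop}\label{local}
Fix $\ep > 0$. There is a fixed positive integer $k$ such that, for all sufficiently large fixed $R$,
\[
\EE\,|\Lambda(\de) - \Lambda(\de_{k,R})| \ll \ep + o(1).
\]
The implied constant is independent of $\ep$, $k$ and $R$. The choice of $k$ and the threshold for $R$ depend only on $\ep$ and on the fixed data and implied constants of \S\ref{situation}.
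\end{sprop}

The proof occupies the rest of the section. Both terms vanish unless the $\aA_j$ are pairwise coprime, so we assume that they are. Put $\aA = \aA_1\aA_2\aA_3$. Let $\mu_3$ be the image of $\mu'$ under $\xi \mapsto \be^h\xi$, multiplied by $\one_{\rm cop}$ and averaged over $\be$. Put
\[
\Pi = \hat\mu_1\hat\mu_2\overline{\hat\mu_3}, \qquad
W_j(\al)^2 = \sum_{\ga \in \Gamma(\aA/\aA_j)} |\hat\mu_j(\al+\ga)|^2 .
\]
Then $\Lambda(\de) = N^d\int_{\mathbb T}\Pi$, and $W_1, W_2 \ll 1$ by lemma \ref{sieve}.

\segment{lw}{A trilinear bound}
We have $\Gamma(\aA) = \bigoplus_j\Gamma(\aA_j)$, and $\hat\mu_j$ is invariant under $\Gamma(\aA_j)$. The Loomis--Whitney inequality $\sum_{i,j,l} |f_{jl}\,g_{il}\,h_{ij}| \le \|f\|_2\|g\|_2\|h\|_2$ gives
\begin{equation}\label{LW}
\sum_{\ga \in \Gamma(\aA)} |\Pi(\al+\ga)| \le W_1(\al)W_2(\al)W_3(\al).
\end{equation}
By Parseval, $\int_{\mathbb T} W_j^2 \ll \Nm\aA/N^d$ for $j = 1,2$. So for any $\Gamma(\aA)$-invariant function $\psi \ge 0$ on $\mathbb T$,
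\begin{equation}\label{minor}
N^d\int_{\mathbb T}\psi|\Pi| \le \frac{N^d}{\Nm\aA}\int_{\mathbb T}\psi W_1W_2W_3 \ll \sup (\psi W_3).
\end{equation}

\segment{katai}{Large values of $W_3$}
Given $\al$, there is a function $\varphi(\xi) = \sum_{\ga \in \Gamma(\aA_1\aA_2)} c_\ga e(\ga\xi)$ with $\sum|c_\ga|^2 = 1$ such that
\[
W_3(\al) = \sum_\xi \mu'(\xi)\, \EE_\be \one_{\rm cop}\,\varphi(\be^h\xi)\, e(\al\be^h\xi).
\]
Let $\rho$ be the majorant of $\mu'$ from \S\ref{fourier}, and apply Cauchy--Schwarz in $\xi$. This bounds $W_3(\al)^2$ by a constant times an average of the sums
\[
\sum_\xi \rho(\xi)\,\varphi(\be^h\xi)\,\overline{\varphi(\be'^h\xi)}\; e\big(\al(\be^h - \be'^h)\xi\big).
\]
Here $\be'$ is an independent copy of $\be$, and only $\be, \be'$ prime to $\aA_1\aA_2$ contribute.

For such $\be$, the functions $e(\ga\be^h\xi)$ are orthogonal in $L^2(\rho)$, as in lemma \ref{sieve}. So each sum is $O(1)$. By \eqref{poisson}, it vanishes unless $\al(\be^h - \be'^h)$ is within $O(1/N')$ of $\aA^*$. Therefore
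\begin{equation}\label{W3}
W_3(\al)^2 \ll \Prob\Big(\dist\big(\al(\be^h - \be'^h), \aA^*\big) \ll 1/N'\Big) \le 1.
\end{equation}

We claim that if this probability is at least $\ep^2$, then
\begin{equation}\label{major}
\dist\big(\al, (k\aA)^*\big) \le R_0/N
\end{equation}
for some fixed $k$ and $R_0$ depending on $\ep$.

Choose a value of $\be'$, and a set $\mathcal E$ of values of $\be$ of probability $\ge \ep^2$, such that for $\be \in \mathcal E$
\[
\al\Delta_\be = \ga_\be + O(1/N'), \qquad \Delta_\be = \be^h - \be'^h, \quad \ga_\be \in \aA^*.
\]
As $\be/M_0$ equidistributes, some $\be_* \in \mathcal E$ has all conjugates of $\Delta_{\be_*}$ of size $\gg_\ep M_0^h$. Then $\al = \ga + O_\ep(1/N)$ with $\ga = \ga_{\be_*}/\Delta_{\be_*}$. For $\be \in \mathcal E$, the element $\ga_{\be_*}\Delta_\be - \ga_\be\Delta_{\be_*}$ of $\aA^*$ has size $O(M_0^{2h}/N)$. It is therefore zero, since nonzero elements of $\aA^*$ have size $\gg N^{-3/10}$. So $\be^h \equiv \be'^h$ modulo the ideal
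\[
\mathfrak k = \{z \in \Oo : z\ga \in \aA^*\}
\]
with probability $\ge \ep^2$.

By \eqref{class}, all primes dividing $\mathfrak k$ lie in $S_{y_1}$. Let $\pP^j$ divide $\mathfrak k$ and have norm $\le y_1^2$. Each unit class modulo $\pP^j$ has probability $\ll \Nm\pP^{-j}$, and a unit has at most $h^{d+1}$ $h$th roots. So $\Nm\pP^j \ll \ep^{-2}$. A prime power divisor of $\mathfrak k$ of larger norm would have a divisor with norm in $(y_1, y_1^2]$, which is now impossible. Hence $\mathfrak k$ divides a fixed integer $k$, and \eqref{major} follows.

\segment{arcs}{The major arcs}
Put
\[
\psi(\al) = 1 - \sum_{\ga \in (k\aA)^*}\Omega\big(N(\al-\ga)/R\big).
\]
The summands have disjoint supports for large $y$, so $0 \le \psi \le 1$. If $R$ is large, then $\psi \le \ep$ wherever \eqref{major} holds. Thus $\psi W_3 \ll \ep$ everywhere, and \eqref{minor} gives
\[
\Lambda(\de) = \int_{F_\infty}\Omega(\theta/R)\sum_{\ga \in \Gamma(k\aA)}\Pi(\ga + \theta/N)\,d\theta + O(\ep).
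\]
The terms with $\ga \in \Gamma(kab)$ add up to exactly $\Lambda(\de_{k,R})$.

For large $y$ the primes of $k$ divide $ab$, so $k$ is prime to the $\bB_j$. Choose $k^d$ representatives $\ga_0$ for $\Gamma(kab)/\Gamma(ab)$. They also represent $\Gamma(k\aA)/\Gamma(\aA)$, and the points $\al = \ga_0 + \theta/N$ are not random. It remains to show, uniformly in nonrandom $\al$, that
\[
\sum_{\ga \in \Gamma(\aA) \setminus \Gamma(ab)}|\Pi(\al+\ga)|
\]
has expectation $o(1)$ on the event that the $\aA_j$ are pairwise coprime.

Define $W_1'$ by omitting the terms $\ga \in \Gamma(b)$ from $W_1$, and $W_2'$ by omitting the terms $\ga \in \Gamma(a)$ from $W_2$. As in \eqref{LW}, our sum is at most
\[
W_1'W_2W_3 + W_1W_2'W_3 \ll W_1' + W_2'.
\]
Condition on $(\bB_1,\mu_1)$. A given $\ga$ can occur in $W_1'$ only if a certain prime, depending on $\ga$, divides $\bB_2\bB_3$. By lemma \ref{sieve}, the expectation of $W_1'^2$ on our event is therefore
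\[
\ll \max_\pP\Prob(\pP \mid \bB_2\bB_3) = o(1).
\]
The same holds for $W_2'$. This proves proposition \ref{local}. \qed

\section{Families of solutions}\label{fam}

\begin{sprop}\label{families}
Let $T = T_1 \sqcup T_2$, and let $h$ be as in proposition \ref{corrector}. Fix $t \in U$ and a finite set $I$, and let $1 \le M \le y^{O(1)}$. For $i \in I$, let $a_i, b_i \in \Oo$ be $h$th powers whose sets of prime divisors are exactly $T_1$ and $T_2$ respectively, and whose conjugates all have absolute value $\asymp M$. Then there are random points $x_i \in X(Z_{>y})$ such that
\begin{enumerate}
\item $x_i = t + o(1)$ in $F_\infty$, and $\|\vv(x_i)\| + \|\vv(1-x_i)\| \ll 1$;
\item for every test polynomial $\Phi$, the number
\[
\EE\,\Phi\big(\vv(x_ib_i/a_i),\ \vv((1-x_i)b_i)\big)
\]
is independent of $i$ up to $o(1)$.
\end{enumerate}
\end{sprop}

We prove this with $x_i = t + O(\eta)$, for an arbitrary small fixed $\eta>0$, and with the bounds in (1) independent of $\eta$. Assertion (2) is automatically uniform over polynomials with coefficients bounded by $1$, since $\Phi$ may depend on $y$. So the proposition follows on letting $\eta$ tend to $0$ slowly.

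\segment{constr}{Construction}
Let $h_F$ be the class number. Let $\varpi$ generate $\prod_{\pP \in P \setminus T}\pP^{h_F}$ and have conjugates of comparable sizes. We use correctors for the modulus
\[
\qQ = \varpi^h\prod_{i \in I}a_ib_i\prod_{\pP \in S_{y_0}}\pP^{\lfloor y_0\rfloor}.
\]
Let $M_1 = y^{K_1}$, and let $\ka_1, \ka_2, \ka_3, \ka_4$ be correctors of sizes $M_1^2$, $M_1^2$, $MM_1$, $M_1$.

Given $i$, put $a = \varpi^ha_i$ and $b = b_i$. For each fixed $k$, the element $kab$ divides $\qQ$ when $y$ is large. The elements $a$, $b$, $-t$ and $1-t$ have $h$th roots in $F_\infty^\times$. Let $\be$ be as in \S\ref{situation}, with $\mathcal B_0$ centered at an $h$th root of $1-t$. Sample $\be_1, \be_2$ from balls of radius $M_0/\log y$, centered so that
\[
a\be_1^h = (-t + o(1))MM_0^h, \qquad b\be_2^h = (1+o(1))MM_0^h.
\]
The elements $\varpi, \be, \be_1, \be_2$ have norm $y^{o(1)}$. So they are smooth, and their vectors $\vv$ are $o(1)$. Put
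\[
c_1 = a\be_1^h\ka_1, \qquad c_2 = b\be_2^h\ka_2, \qquad c_3 = \be^h\ka_3\ka_4.
\]

Fix $K$, independent of $\eta$ and $i$, so large that $M_2 = y^K$ satisfies $y^n\Nm(c_j) \le M_2^{1/10}$ for all $j$. Let $z_1, z_2, z_3$ each be uniform on the smooth squarefree elements prime to $T$ with $|z - M_2| \le \eta M_2$. By lemma \ref{smooth} with $s$ fixed, each value has probability $\ll_\eta M_2^{-d}$. All these random choices are independent. Finally put
\[
\xi_j = c_jz_j, \qquad N = MM_0^hM_1^2M_2,
\]
\[
\Ww = \one[c_1,c_2,c_3 \text{ pairwise coprime}]\;\de(\xi_1+\xi_2-\xi_3).
\]

We will see that $\EE\Ww \asymp 1$. We define $x_i = -\xi_1/\xi_2$, under the probability measure with density proportional to $\Ww$. Then $1 - x_i = \xi_3/\xi_2$, so $x_i \in X(Z_{>y})$, and (1) holds in the form announced.

Let $\vv'$ be $\vv$ with the coordinates in $P$ replaced by $0$. Up to $o(1)$, the random variable in (2) equals
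\[
\phi = \Phi\Big(\vv'\Big(\frac{\ka_1z_1}{\ka_2z_2}\Big),\ \vv'\Big(\frac{\ka_3\ka_4z_3}{\ka_2z_2}\Big)\Big).
\]
So it suffices to prove that $\EE\Ww \asymp 1$, and that $\EE\Ww\phi$ is independent of $i$ up to $o(1)$ for every $\Phi$, including $\Phi=1$.

\segment{upper}{Upper bounds}
We claim that
\begin{equation}\label{gcd}
\EE\Ww \ll 1, \qquad \EE\Big[\Ww\sum_{\pP \mid (\xi_1,\xi_2)}\la_\pP\Big] = o(1).
\end{equation}
Condition on pairwise coprime $c_j$. Each triple $(\xi_j)$ has probability $\ll \Nm(c_1c_2c_3)/N^{3d}$. For ideals $\cC_j$ of norm $\le N^{1/10}$, the number of solutions of $\xi_1+\xi_2 = \xi_3$ with $\xi_j \in \cC_j$ and $|\xi_j| \ll N$ is
\[
\ll \frac{N^d}{\Nm(\cC_3 \cap (\cC_1+\cC_2))}\cdot\frac{N^d}{\Nm(\cC_1\cap\cC_2)}.
\]
Taking $\cC_j = (c_j)$ gives the first bound. Taking $\cC_j = (c_j)\cap\pP$ saves a factor $\Nm\pP$ if $\pP \mid c_1c_2c_3$, and a factor $\Nm\pP^2$ otherwise. The second bound follows from
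\[
\sum_\pP\frac{\la_\pP}{\Nm\pP^2} + \sum_{\pP \mid c_1c_2c_3}\frac{\la_\pP}{\Nm\pP} \ll \frac{\log\log y}{\log y}.
\]
To see this, split the last sum at $\Nm\pP = \log y$ and use $\|\vv(c_1c_2c_3)\| \ll 1$.

\segment{transfer}{Passage to the local equation}
Let $\mM$ run over products of at most $n$ distinct primes of $S_y \setminus P$, and put $\la(\mM) = \prod_{\pP\mid\mM}\la_\pP$. The $z_j$ are squarefree, $\la_\pP \le 1$, and the vectors $\vv(\ka_j)$ are bounded. So expanding $\Phi$ gives
\[
\phi = \sum_{\mM_1 \mid z_1,\ \mM_2 \mid z_2,\ \mM_3 \mid z_3} g\,\la(\mM_1)\la(\mM_2)\la(\mM_3),
\]
where $g \ll 1$ depends only on the $\mM_j$ and the correctors.

By Mertens' estimate, $C = \sum_\mM\la(\mM)/\Nm\mM \asymp 1$. Let $\mM_1,\mM_2,\mM_3$ now be independent random ideals with law $\la(\mM)/(C\Nm\mM)$. They are diffuse, since $\Prob(\pP\mid\mM_j) \le \la_\pP/\Nm\pP$. We have
\[
\phi = C^3\,\EE_{\mM_1,\mM_2,\mM_3}\Big[g\prod_j\Nm\mM_j\,\one[\mM_j\mid z_j]\Big].
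\]
Weight the law of $z_j$ by $\Nm\mM_j\,\one[\mM_j\mid z_j]$, and push it forward under multiplication by $c_1$, $c_2$ or $\ka_3\ka_4$ respectively. The resulting functions $\mu_1,\mu_2,\mu'$ are as in \S\ref{situation}, with
\[
\bB_1 = \be_1^h\ka_1\mM_1, \qquad \bB_2 = \be_2^h\ka_2\mM_2, \qquad \bB_3 = \ka_3\ka_4\mM_3.
\]
The factor $\one_{\rm cop}$ indicates that the ideals $c_j\mM_j$ are pairwise coprime. We remove it from each side of proposition \ref{local}.

First, $C^3\EE[g\Lambda(\de)] = \EE\Ww\phi + o(1)$. Indeed, suppose $\Ww \ne 0$. In a term of the expansion omitted by $\one_{\rm cop}$, some prime of some $\mM_j$ divides two of the $\xi_j$, hence all three. Since $\sum_{\mM\mid z_j}\la(\mM) \ll 1$, the omitted terms total $\ll \sum_{\pP\mid(\xi_1,\xi_2)}\la_\pP$. Now use \eqref{gcd}.

Second, $C^3\EE[g\Lambda(\de_{k,R})] = \EE[\phi\,\de_{k,R}(\xi_1+\xi_2-\xi_3)] + o(1)$. Indeed, by diffuseness, $\one_{\rm cop} = 1$ with probability $1-o(1)$. Whether or not it equals $1$, for each $\xi_3$ we have
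\begin{equation}\label{bounded}
\sum_{\xi_1,\xi_2}\mu_1(\xi_1)\mu_2(\xi_2)\Nm(kab)\,\one[kab\mid\xi_1+\xi_2-\xi_3] \ll k^d,
\end{equation}
because the congruence determines $\xi_1$ modulo $b$ and $\xi_2$ modulo $a$.

Proposition \ref{local} now gives, with the same $k$ and $R$ for all $i$,
\begin{equation}\label{trans}
\EE\Ww\phi = \EE\big[\phi\,\de_{k,R}(\xi_1+\xi_2-\xi_3)\big] + O(\ep) + o(1).
\end{equation}

\segment{evaluate}{The local densities}
By \eqref{bounded} and uniform continuity, we may replace the factor $D_R$ in \eqref{trans} by
\[
\mathfrak J = D_R\Big(\frac{-tz_1 + z_2 - (\be/M_0)^hz_3}{M_2}\Big).
\]
Put
\[
\Oo_1 = \prod_{\pP\mid b}\Oo_\pP, \qquad \Oo_2 = \prod_{\pP\mid a}\Oo_\pP, \qquad H_j = (\Oo_j^\times)^h,
\]
and give $\Oo_j$ its additive Haar probability measure. These objects do not depend on $i$. By \S\ref{hensel} we have $c_1, c_3 \in H_1$ and $c_2, c_3 \in H_2$. Since $z_3$ is squarefree and $\pP^h\Oo_\pP \subset h^2\pP^2\Oo_\pP$, the set $z_3H_1$ is stable under translation by $b\Oo_1$. Likewise $z_3H_2$ is stable under translation by $a\Oo_2$.

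Now average over $\ka_3$ alone, or over $\ka_4$ alone. Modulo $kab$, the element $\xi_3$ is then distributed as a Haar-random element of $z_3H_1\times z_3H_2$. So the average of $\Nm(kab)\,\one[kab\mid\xi_1+\xi_2-\xi_3]$ is
\[
\mathfrak S = \prod_{j=1}^2\frac{\one[\xi_1+\xi_2\in z_3H_j]}{\vol(z_3H_j)} = \prod_{j=1}^2\frac{\one[z_j\in z_3H_j]}{\vol(z_3H_j)}.
\]
Because $\Phi$ has degree $\le 1$ in $w$, we can write $\phi$ as the sum of a term not involving $\ka_3$ and a term not involving $\ka_4$. In each term we average over the missing corrector. This gives
\begin{equation}\label{main}
\EE\Ww\phi = \EE[\phi\,\mathfrak S\,\mathfrak J] + O(\ep) + o(1).
\end{equation}
The main term involves only $\be$, the $z_j$ and the correctors, so it does not depend on $i$. As $\ep$ is arbitrary, $\EE\Ww\phi$ is independent of $i$ up to $o(1)$.

\segment{positive}{Positivity}
Suppose $\eta$ is small and $|z-1| \le \eta$. The image of the uniform law on $\mathcal B_0$ under $s\mapsto s^hz$ has density bounded below on a neighborhood of $1-t$ independent of $\eta$. Hence $\EE_\be\mathfrak J \ge c_0 - o(1)$ uniformly in the $z_j$, where $c_0>0$ is the same for all large $R$.

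Put $g_j(z) = \Prob(z_j\in zH_j)/\vol(zH_j)$, so that $\EE\mathfrak S = \EE[g_1(z_3)g_2(z_3)]$. Since $z_3$ has the same law as $z_j$, the number $\EE[1/g_j(z_3)]$ is a sum of volumes of distinct $H_j$-orbits. So it is at most $1$. H\"older's inequality gives
\[
1 \le \EE[g_1(z_3)g_2(z_3)]\cdot\EE[1/g_1(z_3)]\cdot\EE[1/g_2(z_3)] \le \EE\mathfrak S.
\]
Taking $\phi = 1$ and $\ep$ small in \eqref{main}, we obtain $\EE\Ww\gg1$. This proves proposition \ref{families}. \qed

\section{Independence}\label{indepsec}

\segment{normalize}{Normalization}
Suppose theorem \ref{indep} fails along a sequence $y\to\infty$. Scale each relation so that the largest absolute value of a coefficient of the $\Phi_f$ is $1$. Let $j$ be the greatest degree in which the coefficients do not tend uniformly to $0$. After passing to a subsequence, some $\Phi_f$ has a monomial of degree $j$ whose coefficient stays away from $0$. Call this monomial \emph{distinguished}, and let $T_0$ be the set of primes occurring in it. Thus $\#T_0\le n$ and $\pP_0\notin T_0$.

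Passing to a subsequence again, choose a fixed prime $\pP_*$ and fixed sets $T_+$, $T_-$ of $n(n+1)$ primes each, so that we have a disjoint union
\[
T = T_0\sqcup T_+\sqcup T_-\sqcup\{\pP_0,\pP_*\}.
\]
We may index $T$ by a fixed set, with the distinguished monomial fixed. We may also assume that the degree $j$ part of each $\Phi_f$, restricted to $\RR^T\times\RR^T$, converges to a form $\Psi_f$. By the linear independence of $\mathcal F$, we can fix $t\in U$ such that the distinguished monomial occurs in
\[
\Psi = \sum_ff(t)\Psi_f = Q(u) + \sum_{\pP\in T}Q_\pP(u)w_\pP.
\]
Here $Q_{\pP_0} = 0$, and no term involves $u_{\pP_0}$.

\begin{slm}\label{vanish}
Let $T = T_1\sqcup T_2$, where each part contains a prime outside $T_0$. If $u\in\RR^T$ has coordinate sum zero on both $T_1$ and $T_2$, then
\[
Q(u) + \sum_{\pP\in T_2}Q_\pP(u)u_\pP = 0.
\]
\end{slm}

\begin{proof}
Let $\pP_1\in T_1$ and $\pP_2\in T_2$ be fixed primes, and put $T' = T\setminus\{\pP_1,\pP_2\}$. For $\pP\in T'$ put $l_\pP = hh_F\lceil1/\la_\pP\rceil$. We may assume that each $\la_\pP l_\pP$ converges; the limit is positive. Let $M = y^K$ with $K$ fixed and large.

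For $i\in I = \{1,\dots,n+1\}^{T'}$, consider the ideal $\prod_{\pP\in T_1\cap T'}\pP^{i_\pP l_\pP}$. Multiply it by a positive power of $\pP_1^{hh_F}$ so that its norm becomes $\asymp M^d$. The result is the $h$th power of a principal ideal. By the unit theorem it is generated by an $h$th power $a_i$ whose conjugates all have absolute value $\asymp M$. Define $b_i$ in the same way from $T_2$.

The coordinates of $\vv(a_i)$ have sum $dK+o(1)$, and so do those of $\vv(b_i)$. Hence
\[
\big(\vv(a_i/b_i),\vv(1/b_i)\big) = \ell(i) + o(1)
\]
for a fixed affine map $\ell:\RR^{T'}\to\RR^T\times\RR^T$. The image of its linear part $\ell_0$ consists of all pairs $(u,u\one_{T_2})$ with $u$ as in the lemma.

Let $x_i$ be given by proposition \ref{families}, and put
\[
\mathbf r_i = \big(\vv(x_ib_i/a_i),\vv((1-x_i)b_i)\big).
\]
Let $\Phi$ be the part of degree $\le j$ of $\sum_ff(t)\Phi_f$. Evaluate the assumed relation at $x_i$. The vectors involved are bounded, the coefficients of degree $>j$ are $o(1)$, and $f(x_i) = f(t)+o(1)$. So $\Phi(\ell(i)+\mathbf r_i) = o(1)$.

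Fix $i_0\in I$. Since $\Phi(\ell(i)+\cdot)$ is a test polynomial, proposition \ref{families}(2) gives
\[
\EE\,\Phi(\ell(i)+\mathbf r_{i_0}) = o(1)\qquad\text{for all }i\in I.
\]
The left side is a polynomial in $i$ of degree $\le j\le n$. It tends to $0$ on the grid $I$, so its coefficients tend to $0$. Its part of degree $j$ does not involve $\mathbf r_{i_0}$, and converges to $\Psi\circ\ell_0$. Thus $\Psi\circ\ell_0 = 0$.
\end{proof}

\segment{endindep}{End of the proof of theorem \ref{indep}}
Give $u$ arbitrary values in $\{1,\dots,n+1\}$ on $T_0$. Put $u = \pm1$ on $T_\pm$, $u_{\pP_*} = 0$, and $u_{\pP_0} = -\sum_{\pP\in T_0}u_\pP$. We apply lemma \ref{vanish} with three kinds of sets $T_2$.

Taking $T_2 = \{\pP_*\}$ gives $Q(u) = 0$. If $j = 0$, this is already a contradiction. So assume $T_0\ne\emptyset$.

Taking one prime from $T_+$ and one from $T_-$ shows that the numbers $Q_\pP(u)$, for $\pP\in T_+\cup T_-$, have a common value $c$.

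Finally, let $\pP\in T_0\cup\{\pP_0\}$, so that $0<|u_\pP|\le n(n+1)$. Let $T_2$ consist of $\pP$ and $|u_\pP|$ primes of $T_+\cup T_-$ at which $u$ has the opposite sign. We get $Q_\pP(u) = c$. Since $Q_{\pP_0} = 0$, we have $c = 0$.

So $Q$ and the $Q_\pP$ with $\pP\in T_0$, viewed as polynomials in $u|_{T_0}$, vanish on a grid of side $n+1$. They therefore vanish identically. As $\Psi$ is homogeneous, the coefficient of the distinguished monomial is unaffected by substituting constants for the variables outside $T_0$. So that coefficient is zero, a contradiction. \qed

\section{Basis for receding $Z$}\label{basis}

\begin{slm}\label{arch}
Let $g$ run over the monomials in the functions $\log|t_\si|$, $\si\in\Sigma$. The functions $g(t)$ and $g(t)\Ll_k(t_\si)$, for $k\ge1$ and $\si\in\Sigma_k$, are linearly independent on $U$.
\end{slm}

\begin{proof}
Write $l_\si = \log|t_\si|$, and suppose that $R_0(l)+\sum R_{k,\si}(l)\Ll_k(t_\si) = 0$ for some polynomials $R_0$, $R_{k,\si}$. Put $t_\si = r_\si\zeta_\si$ with $0<r_\si<1$ and $|\zeta_\si| = 1$, where $\zeta_\si = -1$ at real places. By monodromy, the functions $\log r_\si$ are algebraically independent over the ring of convergent power series in the $r_\si$. So we may compare coefficients of monomials in the $r_\si$.

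The constant term gives $R_0 = 0$. The coefficient of $r_\si^s$ gives
\[
\sum_kR_{k,\si}(l)\,\Re_k(\zeta_\si^s)\sum_{j<k}\frac{2^jB_j}{j!}\,l_\si^j\,s^{j-k} = 0\qquad(s\ge1).
\]
At a real place only odd $k$ occur. At a complex place, varying $\zeta_\si$ separates odd $k$ from even $k$. So for each parity we may drop the factor $\Re_k(\zeta_\si^s)$. The inner sum is a monic polynomial of degree $k$ in $1/s$. Hence all $R_{k,\si}$ vanish.
\end{proof}

\segment{proofspan}{Proof of theorem \ref{span}}
Let $Z = Z_{>y}$, and let $\nu\in\bigoplus_{k=2}^n\nN^G_{-k}\otimes\RR$ annihilate all the vectors in the theorem. We must show that $\nu = 0$.

Put $V = E_1\otimes\RR$, and let $(\tau_i)$ be a basis of $V^\vee$. The abelian ideal $\nN^G_{\le-2}\otimes\RR$ is a module over $\operatorname{Sym}V^\vee$ through the bracket. By \S\ref{mtm} and \S\ref{real}, the $\tau_i$ and the $r_{k,\si}$ generate $\nN\otimes\RR$. So we can write
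\[
\nu = \sum_{i<j}R_{ij}\cdot[\tau_i,\tau_j]+\sum_{k=2}^n\sum_{\si\in\Sigma_k}R_{k,\si}\cdot r_{k,\si},
\]
where $R_{ij}$ and $R_{k,\si}$ are polynomial functions on $V$ of degree $\le n-2$. By \eqref{bracket}, our assumption reads
\begin{equation}\label{relation}
Q(x,1-x)+\sum_{k,\si}R_{k,\si}(x)\,\Ll_k(\si x) = 0\qquad(x\in X(Z)),
\end{equation}
where
\[
Q(u,w) = \sum_{i<j}R_{ij}(u)\big(\tau_j(u)\tau_i(w)-\tau_i(u)\tau_j(w)\big).
\]

Fix a prime $\pP_0$. By the $S$-unit theorem, the forms $\log|\si(\cdot)|$ for $\si\in\Sigma$, together with the forms $\la_\pP v_\pP$ for $\pP\in S_y\setminus\{\pP_0\}$, are a basis of $V^\vee$. Expand $Q$ and the $R_{k,\si}$ in these coordinates, and recall that $\log|1-\si x| = -\Ll_1(\si x)$. Then \eqref{relation} takes the form considered in theorem \ref{indep}. The set $\mathcal F$ consists of the functions of lemma \ref{arch} with $k\le n$ and $\deg g\le n$, and is independent of $y$. So for $y$ large in terms of $F$ and $n$, we have $Q = 0$ and all $R_{k,\si} = 0$.

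The equation $Q = 0$ says that $\sum R_{ij}\otimes\tau_i\wedge\tau_j$ is a cycle in the Koszul complex $\operatorname{Sym}V^\vee\otimes\bigwedge^\bullet V^\vee$. It is therefore a boundary. By the Jacobi identity, boundaries map to zero in $\nN^G\otimes\RR$. Hence $\nu = 0$. \qed

\segment{proofdepth}{Proof of theorem \ref{depth}}
Put $B = L^G_{\ge2}(F)$ and $C_0L_n = 0$. The iterated truncated cobracket, which is dual to the bracket of $k$ elements of $\nN_{\le-2}$, embeds $C_kL_n/C_{k-1}L_n$ in the degree $n$ part of $\operatorname{coLie}_k(B)$. The latter space is a quotient of $B^{\otimes k}$.

We use two consequences of Goncharov's coproduct formula, recorded in \cite[\S3]{CGRR}. They hold motivically because the coproduct formula does \cite{Gon3}. First, $D_kL_n\subset C_kL_n$. Second, for $k \le n/2$, the depth $k$ multiple polylogarithm $\Liu_{n-k;1,\dots,1}(x_1,\dots,x_k)$ is sent by the above map, up to sign, to the class of
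\[
\sum_{n_1+\dots+n_k = n,\ n_i\ge2}\Liu_{n_1}(x_1)\otimes\dots\otimes\Liu_{n_k}(x_k).
\]

This tensor is the degree $n$ component of $\mathbf L(x_1)\otimes\dots\otimes\mathbf L(x_k)$, where $\mathbf L(x) = \sum_{j=2}^n\Liu_j(x)$. Letting $y \to \infty$ in theorem \ref{span}, we see that the $\mathbf L(x)$ span $B_2\oplus\dots\oplus B_n$. So our tensors span the degree $n$ part of $B^{\otimes k}$. For $k > n/2$ that part is zero. In either case $C_kL_n = D_kL_n+C_{k-1}L_n$, and induction on $k$ finishes the proof. \qed

\section{Loci algorithm}\label{loci}

\segment{goal}{}
We prove theorem \ref{pc}(1). Let $Z = \Spec\ZZ[1/S]$. We assume $p$ odd, since $X(\ZZ_2) = \emptyset$. A $p$-adic number is \emph{computable} if we have a procedure which approximates it to any precision. A nonzero computable number can be certified nonzero in finite time, and then inverted. We never need to certify that a number is zero.

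The geometric algorithm of \cite[\S7]{DCC} halts unconditionally. It gives generators of the ideal of \S\ref{appl} in terms of abstract homogeneous free generators of $\nN(Z)$. Scheme theoretic images commute with field extension, so we may use free generators of $\nN(Z)\otimes\Qp$. Let $\sum_k\epsilon_k$ be the logarithm of the $p$-adic period point, with $\epsilon_k$ of degree $-k$. Our task is to compute the coordinates of $\epsilon_1,\dots,\epsilon_n$ in $\nN^G(Z)\otimes\Qp$ for one choice of free generators.

In \cite{DCC} this involves dividing by $p$-adic zeta values, and requires $p$ to exceed all the auxiliary primes. We avoid both by using the \'etale realization.

\segment{galois}{Galois elements}
Let $G_\QQ$ be the absolute Galois group, $G_p$ a decomposition group, and $\chi$ the $p$-adic cyclotomic character. Elements of $G_\QQ$ and of $G_p$ can be specified by successive choices along an exhausting tower of finite Galois extensions. This gives effectively enumerable dense sets of computable elements. Our searches range over these sets.

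Choose $g_0\in G_p$ with $\chi(g_0)\equiv1+p\pmod{p^2}$, and choose a generator of $\Zp(1)$. The eigenspaces of $g_0$ split the weight filtration of every mixed Tate motive. They thus identify the $p$-adic realization with $\omega\otimes\Qp$. Each $g\in G_\QQ$ then acts as $u(g)\chi(g)$, with $u(g)\in\pi_1^\un(\Spec\QQ)(\Qp)$. Let $\nu_k(g)$ be the component of $\log u(g)$ of degree $-k$.

For $x\in X(\QQ)$, the numbers $\langle\logu(x),\nu_1(g)\rangle$ and $\langle\Liu_k(x),\nu_k(g)\rangle$ are computable. Indeed, the Galois action on the polylogarithmic torsor of paths from the tangential base point to $x$ can be read, to any precision, from the fibers of the covers obtained by adjoining
\[
z^{1/p^r}\quad\text{and}\quad(1-\zeta z^{1/p^r})^{1/p^r}\qquad(\zeta^{p^r} = 1).
\]
The depth $n$ torsor over $\Qp$ has a unique $g_0$-fixed path $\ga_x$. We find it by solving successive linear equations with coefficients $\chi(g_0)^j-1 \ne 0$. The same procedure splits the polylogarithmic quotient itself. The path $\ga_x$ is the canonical $\Gm$-fixed path, so $\ga_x^{-1}g(\ga_x)$ is the value at $u(g)$ of the motivic cocycle of $x$. This cocycle is a graded homomorphism \cite[\S2.3]{DCC}, and taking logarithms gives the required numbers.

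By \eqref{bracket}, we can therefore compute the value on $\Liu_k(x)$ of any Lie word in the $\nu_j(g)$ and the valuations $\tau_q = v_q$.

\segment{gens}{Generators}
For odd $k\ge3$, the element $\Liu_k(-1)$ is primitive and has nonzero real period, so it spans $E_k$. By Soul\'e \cite{Sou}, $E_k$ injects into $H^1(\QQ,\Qp(k))$. So a search finds $g_k \in G_\QQ$ with
\[
\langle\Liu_k(-1),\nu_k(g_k)\rangle\ne0.
\]
Put $\si_k = \nu_k(g_k)$. For every finite set $S'$ of primes, the $\tau_q$ with $q\in S'$ and the $\si_k$ freely generate $\nN(\ZZ[1/S'])\otimes\Qp$. If $S'\supset S$, the projection to $\nN(Z)\otimes\Qp$ kills the $\tau_q$ with $q\notin S$ and preserves the other generators. We have $\epsilon_1 = \sum_{q \in S}\log_p(q)\,\tau_q$ in $\nN(Z)\otimes\Qp$.

\segment{search}{Coordinates}
Let $2\le k\le n$. For each $y$ with $S_y \supset S$, linear algebra gives a basis of $\nN^G_{-k}(Z_{>y})\otimes\Qp$ consisting of Lie words in these generators. We search over $y$, finite lists of points $x \in X(Z_{>y})$, and precisions, until the pairing of this basis with the $\Liu_k(x)$ is certified invertible. By theorem \ref{span}, the search halts.

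Consequently, if a $\Qp$-valued linear form on $L_k^G(\QQ)$ has computable values on all the $\Liu_k(x)$, we can compute its coordinates in $\nN^G(Z_{>y})\otimes\Qp$. Projecting gives its coordinates in $\nN^G(Z)\otimes\Qp$.

\segment{period}{The period point}
It remains to extend $\epsilon_k$ to such a linear form. Some care is needed, because the points found in \S\ref{search} may have bad reduction at $p$.

Work with motives unramified at $p$, that is, over $\ZZ_{(p)}$. Their realizations are crystalline, and the period point compares the Frobenius and Hodge splittings of the weight filtration \cite{CU}. Let $\cC$ be the graded Lie algebra generated by the $\epsilon_j$. We claim that $\cC$ is also generated by the $\nu_j(g)$ with $g\in G_p$.

Indeed, for such a motive $M$, the $G_p$-subrepresentations correspond to the graded subspaces of $\omega(M)\otimes\Qp$ stable under the $\nu_j(g)$. The admissible filtered $\varphi$-submodules correspond to the graded subspaces stable under the $\epsilon_j$. These are the same subspaces, since $D_{\rm cris}$ is an equivalence compatible with the weight filtration. The claim follows from Chevalley's theorem that an algebraic subgroup is determined by the subspaces it stabilizes.

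The image of $\cC_{-k}$ in the Goncharov quotient is spanned by the $k-1$ elements $\operatorname{ad}(\epsilon_1)^{k-j}\epsilon_j$ with $2\le j\le k$. For $z\in X(\ZZ_{(p)})$, their values on $\Liu_k(z)$ are
\[
\log_p(z)^{k-j}\,l_j(z),\qquad l_j(z) = \langle\Liu_j(z),\epsilon_j\rangle.
\]
Here $l_j$ is Coleman's $\Li_j$ plus an explicit rational combination of the $\log_p^i\cdot\Li_{j-i}$ with $i\ge1$. It is computable by Besser--de Jeu \cite{BdJ}. The functions $\log_p,\Li_1,\Li_2,\dots$ are algebraically independent, and $X(\ZZ_{(p)})$ is dense in $X(\Zp)$. So these $k-1$ functions of $z$ are linearly independent.

A search therefore finds points $z_1,\dots,z_{k-1}\in X(\ZZ_{(p)})$, and Lie words $\theta_1,\dots,\theta_{k-1}$ of degree $-k$ in the $\nu_j(g)$ with $g\in G_p$, such that
\[
\det\big(\langle\Liu_k(z_i),\theta_j\rangle\big)\ne0.
\]
Then $\epsilon_k = \sum c_j\theta_j$ on $L_k^G(\ZZ_{(p)})$, and we compute the $c_j$ from the values $l_k(z_i)$. The right side is defined on all of $L_k^G(\QQ)$, and has computable values on every $\Liu_k(x)$ by \S\ref{galois}. So \S\ref{search} gives the coordinates of $\epsilon_k$.

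We substitute these coordinates into the output of the geometric algorithm, symmetrize, and expand the resulting Coleman functions on residue disks by \cite{BdJ}. This proves theorem \ref{pc}(1). \qed

\section{Point counting algorithm}\label{count}

\segment{pcconstr}{}
The last step follows \cite{DC, DCC}, except that we run all primes in parallel. The \emph{index} of a nonzero power series converging on $\Zp$ is the largest exponent at which the absolute value of the coefficient is maximal. By Strassmann's theorem it bounds the number of zeros in $\Zp$, counted with multiplicity. The tails of our expansions have effective bounds \cite{BdJ}, so the index of a nonzero series is certified at some finite precision.

At stage $r$ we list the points of $X(Z)$ of height $\le r$. For all $p\in Z$ and all $n,j$ with $p,n,j\le r$, we compute the equations of $X(\Zp)_n$ to precision $p^{-r}$ on each ball $z_0+p^j\Zp\subset X(\Zp)$. A ball is \emph{cleared} if it contains $e\le1$ listed points and some equation has certified index $e$ on it. If all balls are cleared for some triple $(p,n,j)$, we halt and output the list. Each stage is finite, by theorem \ref{pc}(1).

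\segment{pcproof}{}
Suppose the algorithm halts at $(p,n,j)$. By Strassmann's theorem, $X(\Zp)_n$ is reduced and consists of the listed points. Since it contains $X(Z)$, the output is $X(Z)$, and the loci converge at $p$.

Conversely, suppose that $X(\Zp)_n$ is the reduced space $X(Z)$. At each point of $X(\Zp)\setminus X(Z)$ some equation is nonzero, and at each point of $X(Z)$ some equation has a simple zero. On all small balls about the point, that equation has index $0$ or $1$ respectively. By compactness, one value of $j$ serves for all points, and $X(Z)$ is finite. So all balls are cleared once $r$ is large. This proves theorem \ref{pc}(2). \qed

\begin{thebibliography}{CGRR}

\bibitem[BD]{BD} A. Beilinson and P. Deligne, \emph{Interpr\'etation motivique de la conjecture de Zagier reliant polylogarithmes et r\'egulateurs}, in Motives, Proc. Sympos. Pure Math. 55, Part 2 (1994).

\bibitem[BdJ]{BdJ} A. Besser and R. de Jeu, \emph{$\Li^{(p)}$-service? An algorithm for computing $p$-adic polylogarithms}, Math. Comp. 77 (2008).

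\bibitem[Bor]{Bor} A. Borel, \emph{Cohomologie de $\mathrm{SL}_n$ et valeurs de fonctions z\^eta aux points entiers}, Ann. Scuola Norm. Sup. Pisa (4) 4 (1977).

\bibitem[Bur]{Bur} J. I. Burgos Gil, \emph{The regulators of Beilinson and Borel}, CRM Monograph Series 15 (2002).

\bibitem[CGRR]{CGRR} S. Charlton, H. Gangl, D. Radchenko and D. Rudenko, \emph{On the Goncharov depth conjecture and polylogarithms of depth two}, arXiv:2210.11938.

\bibitem[C\"U]{CU} A. Chatzistamatiou and S. \"Unver, \emph{On $p$-adic periods for mixed Tate motives over a number field}, Math. Res. Lett. 20 (2013).

\bibitem[CDC]{CDC} D. Corwin and I. Dan-Cohen, \emph{The polylog quotient and the Goncharov quotient in computational Chabauty--Kim theory I}, arXiv:1812.05707.

\bibitem[CDL]{CDL} D. Corwin, I. Dan-Cohen and M. L\"udtke, \emph{Mixed Tate Chabauty--Kim beyond the polylog quotient}, arXiv:2610.25365.

\bibitem[DC]{DC} I. Dan-Cohen, \emph{Mixed Tate motives and the unit equation II}, arXiv:1510.01362.

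\bibitem[DCC]{DCC} I. Dan-Cohen and D. Corwin, \emph{The polylog quotient and the Goncharov quotient in computational Chabauty--Kim theory II}, arXiv:1811.07364.

\bibitem[DW1]{DW1} I. Dan-Cohen and S. Wewers, \emph{Explicit Chabauty--Kim theory for the thrice punctured line in depth two}, Proc. London Math. Soc. 110 (2015).

\bibitem[DW2]{DW2} I. Dan-Cohen and S. Wewers, \emph{Mixed Tate motives and the unit equation}, arXiv:1311.7008.

\bibitem[DG]{DG} P. Deligne and A. B. Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ecole Norm. Sup. (4) 38 (2005).

\bibitem[Dra]{Dra} S. Drappeau, \emph{Sur les solutions friables de l'\'equation $a+b=c$}, arXiv:1203.1742.

\bibitem[FH]{FH} N. Frantzikinakis and B. Host, \emph{Higher order Fourier analysis of multiplicative functions and applications}, arXiv:1403.0945.

\bibitem[Gon1]{Gon1} A. B. Goncharov, \emph{Geometry of configurations, polylogarithms, and motivic cohomology}, Adv. Math. 114 (1995).

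\bibitem[Gon2]{Gon2} A. B. Goncharov, \emph{Multiple polylogarithms and mixed Tate motives}, arXiv:math/0103059.

\bibitem[Gon3]{Gon3} A. B. Goncharov, \emph{Galois symmetries of fundamental groupoids and noncommutative geometry}, Duke Math. J. 128 (2005).

\bibitem[GR]{GR} A. B. Goncharov and D. Rudenko, \emph{Motivic correlators, cluster varieties and Zagier's conjecture on $\zeta_F(4)$}, arXiv:1803.08585.

\bibitem[Gre]{Gre} B. Green, \emph{Roth's theorem in the primes}, Ann. of Math. 161 (2005).

\bibitem[Har]{Har} A. J. Harper, \emph{Minor arcs, mean values, and restriction theory for exponential sums over smooth numbers}, arXiv:1408.1662.

\bibitem[K\'at]{Kat} I. K\'atai, \emph{A remark on a theorem of H. Daboussi}, Acta Math. Hungar. 47 (1986).

\bibitem[KRS]{KRS} A. Kupers, D. Rudenko and I. Sierra, \emph{Mixed Tate motives over number fields}, arXiv:2608.26392.

\bibitem[LS]{LS} J. C. Lagarias and K. Soundararajan, \emph{Counting smooth solutions to the equation $A+B=C$}, arXiv:1102.4911.

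\bibitem[LL]{LL} X. Li and M. L\"udtke, \emph{Polylogarithmic Chabauty--Kim loci over number fields}, arXiv:2608.20615.

\bibitem[Sou]{Sou} C. Soul\'e, \emph{On higher $p$-adic regulators}, in Algebraic $K$-theory (Evanston 1980), Lecture Notes in Math. 854 (1981).

\bibitem[Snd]{Snd} K. Soundararajan, \emph{The distribution of smooth numbers in arithmetic progressions}, in Anatomy of integers, CRM Proc. Lecture Notes 46 (2008).

\bibitem[Zag]{Zag} D. Zagier, \emph{Polylogarithms, Dedekind zeta functions and the algebraic $K$-theory of fields}, in Arithmetic algebraic geometry (Texel, 1989), Progr. Math. 89 (1991).

\end{thebibliography}

\end{document}
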